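\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\T}{\mathcal T}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\res}{Res}

\title[Limiting distributions]{Limiting distributions of shifted convolution sums and quadratic Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
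We study the shifted convolution sums of a holomorphic Hecke eigenform and the Weyl sums over the roots of $\nu^2+d\equiv0$. We prove that both, divided by the square root of their length, have a finite positive variance and a limiting distribution. The cut-off is sharp, and nothing is assumed about multiplicities or linear relations in the spectrum of the modular surface.
\end{abstract}

\maketitle

\section{Introduction}

When an arithmetic sum $A(X)$ of length $X$ is expected to exhibit square-root cancellation, one may ask whether $A(X)/\sqrt X$ has a variance and a limiting distribution. For the normalized remainders in the Euclidean circle and divisor problems the corresponding questions were answered by Cram\'er \cite{Cr} and Heath-Brown \cite{HB}. They are harder when the oscillations come from the spectrum of a hyperbolic surface. We consider two classical sums of this kind. In both of them $h\ge1$ is a fixed integer.
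\begin{enumerate}[label=(\alph*)]
\item Let $f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz)$ be a cuspidal Hecke eigenform of weight $k$ and level $1$, with $\lambda_f(1)=1$ and $e(z)=e^{2\pi iz}$. Its \emph{shifted convolution sum} is
\[
A(X)=\sum_{n\le X}\lambda_f(n)\lambda_f(n+h).
\]
\item Let $d\ge1$ be an integer. The \emph{Weyl sum} for the roots of $\nu^2+d$ is
\[
A(X)=\sum_{n\le X}\rho_h(n),\qquad
\rho_h(n)=\sum_{\substack{\nu\bmod n\\ \nu^2+d\equiv0\ (n)}}e\Big(\frac{h\nu}{n}\Big).
\]
\end{enumerate}
In case (a) Jutila \cite{Ju} proved $A(X)\ll X^{2/3+\e}$. Nordentoft, Petridis and Risager \cite{NPR} showed that the mean square of $A$ over $[X,2X]$ is $O(X^{1+\e})$. In case (b) Hooley \cite{Ho} proved $A(X)\ll X^{3/4+\e}$. Bykovski\u{\i} \cite{By} and Hejhal \cite{He} brought in spectral theory, which lowers the exponent to $2/3$. In neither case does it seem to have been known whether the variance is finite.

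The question goes back to Phillips and Rudnick \cite{PR}, who studied it for the hyperbolic circle problem. There Chamizo \cite{Ch} and Cherubini \cite{Che} bounded the mean square with a loss of $(\log X)^2$ and $\log X$ respectively. Chatzakos, Cherubini, Lester and Risager \cite{CCLR} reduced the loss to $(\log X)^{3/4}$ for Heegner points of different discriminants. Chatzakos and Dimakis \cite{CD} treat almost all pairs of centres on a compact surface. Cherubini and Risager \cite{CR} obtained a variance and a limiting distribution after smoothing the remainder by a fractional integral.

We answer the question for the sums (a) and (b), without smoothing.

\begin{thm}\label{main}
Let $A$ be as in \textup{(a)} or \textup{(b)}. There is a probability measure $\mu$ on $\R$, with mean zero and variance $0<\sigma_A^2<\infty$, such that
\[
\lim_{X\to\infty}\frac1{\log X}\int_1^X g\Big(\frac{A(x)}{\sqrt x}\Big)\frac{dx}{x}=\int_\R g\,d\mu
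\]
for every continuous function $g$ with $g(y)=O(1+y^2)$. In particular
\[
\int_1^X A(x)^2\,\frac{dx}{x^2}\sim\sigma_A^2\log X .
\]
\end{thm}

Since $\mu$ gives positive mass to both open half-lines, the typical size of $A(x)$ is exactly $\sqrt x$.

\begin{cor}
If $\xi(x)\to\infty$, then $\abs{A(x)}\le\xi(x)\sqrt x$ on a set of logarithmic density one. For some $c>0$, each of the inequalities $A(x)>c\sqrt x$ and $A(x)<-c\sqrt x$ holds on a set of positive lower logarithmic density.
\end{cor}

Behind Theorem \ref{main} lies the fact that
\[
R(u)=e^{-u/2}A(e^u)
\]
is almost periodic in the sense of Besicovitch. Let $1/4+t_j^2$ be the cuspidal eigenvalues of the modular surface. In \eqref{bt} we define explicit numbers $b(t)$, which vanish unless $\abs t$ is one of the $t_j$.

\begin{thm}\label{ap}
Put $R_K(u)=\sum_{\abs t\le K}b(t)e^{itu}$. For large $K$ we have
\[
\limsup_{S\to\infty}\frac1S\int_0^S\abs{R(u)-R_K(u)}^2du\ll\frac1{\log\log K}.
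\]
Moreover $\sigma_A^2=\sum_t\abs{b(t)}^2$.
\end{thm}

The difficulty is that the $t_j$ might cluster. The trace formula separates them only at the scale $1/\log t_j$, as in the work of B\'erard \cite{Be}. This bounds the contribution of $K<t_j\le2K$ to the variance by $O(1/\log K)$, and the sum over dyadic $K$ just diverges.

We gain the missing factor from the Hecke operators. Each spectral coefficient is the product of a Fourier coefficient and a period of a Maass form. We show that these two factors are concentrated on nearly disjoint sets of forms, which can be told apart by their Hecke eigenvalues at small primes. Savings of this type come from Radziwi\l\l{} and Soundararajan \cite{RS}. They were brought to hyperbolic lattice counting in \cite{CCLR}, which is the work closest to ours. We need no formula relating periods to central $L$-values. In case (a) we use instead the analytic continuation method of Sarnak \cite{Sa} and Bernstein and Reznikov \cite{BR}, and we regroup a product of four forms as in \cite{MV,BJN}.

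The method does not settle the original question of Phillips and Rudnick, where the two centres coincide, and it does not apply to the divisor function. In those problems the two factors are concentrated on the same forms.

Throughout, implied constants may depend on $f$, $d$, $h$ and $\e$.

\section{Spectral expansions of the generating series}

Let $\G=\mathrm{PSL}_2(\Z)$. Let $(u_j)$ be an orthonormal basis of real-valued Hecke--Maass cusp forms, with spectral parameters $t_j>1$ and Hecke eigenvalues $\lambda_j(n)$. For $n\ge1$, the $n$th Fourier coefficients of $u_j$ and of the Eisenstein series $E(z,1/2+it)$ are $a_j(n)\sqrt yK_{it_j}(2\pi ny)$ and $a(t,n)\sqrt yK_{it}(2\pi ny)$, where
\[
a_j(n)=a_j(1)\lambda_j(n),\qquad
a(t,n)=\frac{2\pi^{1/2+it}\sum_{n_1n_2=n}(n_1/n_2)^{it}}{\G(1/2+it)\zeta(1+2it)}.
\]
We use Selberg's Poincar\'e series \cite{Se}
\[
U_h(z,s)=\sum_{\gamma\in\G_\infty\backslash\G}\Im(\gamma z)^se(h\gamma z),\qquad \Re s>1 .
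\]
Its spectral expansion (see \cite[Section 2]{NPR}) is
\begin{equation}\label{poincare}
\begin{split}
U_h(z,s)={}&\sum_j\overline{a_j(h)}M(s,t_j)u_j(z)\\
&+\frac1{4\pi}\int_\R\overline{a(t,h)}M(s,t)E(z,\tfrac12+it)\,dt,
\end{split}
\end{equation}
where
\[
M(s,t)=\sqrt\pi\,(4\pi h)^{1/2-s}\,\frac{\G(s-1/2+it)\G(s-1/2-it)}{\G(s)} .
\]
The expansion converges in $L^2$ and locally uniformly in $z$.

To treat the two cases together we attach to each a period $\Pi$, coefficients $\alpha(n)$, and two normalizing factors $N(s)$ and $W(t)$. In case (a) we put
\begin{gather*}
\Pi(\phi)=\int_{\G\backslash\HH}\phi(z)\,y^k\abs{f(z)}^2\frac{dx\,dy}{y^2},\\
\alpha(n)=\lambda_f(n-h)\lambda_f(n)\Big(1-\frac hn\Big)^{\frac{k-1}2},\\
N(s)=\frac{(4\pi)^{s+k-1}}{\G(s+k-1)},\qquad W(t)=(1+\abs t)^{k-1},
\end{gather*}
with $\alpha(n)=0$ for $n\le h$. In case (b) we let $\Lambda$ be the set of points $(\nu+i\sqrt d)/n$ with $\nu\in\Z$, $n\ge1$ and $n\mid\nu^2+d$. These are the roots in $\HH$ of the positive definite integral binary forms of discriminant $-4d$. Hence $\Lambda$ is a finite union of $\G$-orbits. Writing $\G_w$ for the stabilizer of $w$, we put
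\begin{gather*}
\Pi(\phi)=\sum_{w\in\G\backslash\Lambda}\frac{\phi(w)}{\abs{\G_w}},\qquad
\alpha(n)=\rho_h(n)e^{-2\pi h\sqrt d/n},\\
N(s)=d^{-s/2},\qquad W(t)=e^{\pi\abs t/2}.
\end{gather*}
In both cases $\alpha(n)\ll n^\e$, by Deligne's bound in case (a), and
\begin{equation}\label{AB}
B(X):=\sum_{n\le X}\alpha(n)=A(X)+O(X^\e).
\end{equation}
Unfolding shows that $D(s):=\sum_n\alpha(n)n^{-s}$ equals $N(s)\Pi(U_h(\cdot,s))$. Set
\begin{gather*}
c_j=\Pi(u_j),\qquad c(t)=\Pi(E(\cdot,\tfrac12+it)),\qquad G(s,t)=W(t)N(s)M(s,t),\\
\beta_j=\frac{\overline{a_j(h)}\,c_j}{W(t_j)},\qquad \beta(t)=\frac{\overline{a(t,h)}\,c(t)}{W(t)}.
\end{gather*}
Then \eqref{poincare} gives, for $\Re s>1$,
\begin{equation}\label{expansion}
D(s)=\sum_j\beta_jG(s,t_j)+\frac1{4\pi}\int_\R\beta(t)G(s,t)\,dt .
\end{equation}

The essential estimate concerns the discrete coefficients. We prove it in Section \ref{hecke}.

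\begin{prop}\label{key}
Let $K$ be large, and let $\mathcal I_K$ be the partition of $(K,2K]$ into $\lceil K\log K\rceil$ half-open intervals of equal length. Then
\[
\sum_{I\in\mathcal I_K}\Big(\sum_{t_j\in I}\abs{\beta_j}\Big)^2\ll\frac{K^3}{\log K\,(\log\log K)^2}.
\]
\end{prop}

By Cauchy--Schwarz it implies
\begin{equation}\label{disc}
\sum_{t_j\le K}\abs{\beta_j}\ll K^2 .
\end{equation}

The continuous coefficients are explicit. Let $s=1/2+it$. In case (a) we have
\[
c(t)=\frac{\zeta(s)L(s,\sym^2f)}{N(s)\zeta(2s)}.
\]
In case (b), $c(t)$ equals $\zeta(s)L(s,\chi_{-4d})/\zeta(2s)$ times a bounded factor. We recall Weyl's bound $\zeta(s)\ll(1+\abs t)^{1/6+\e}$ and the bound $1/\zeta(2s)\ll(1+\abs t)^\e$. With the convexity bound for $L(s,\chi_{-4d})$ they give
\begin{equation}\label{contb}
\beta(t)\ll(1+\abs t)^{5/12+\e}\qquad\text{in case (b)}.
\end{equation}
In case (a) we use $\int_{-K}^K\abs{L(s,\sym^2f)}^2dt\ll K^{3/2+\e}$, which follows from the approximate functional equation and the mean value theorem for Dirichlet polynomials. In both cases we obtain $\int_{-K}^K\abs{\beta(t)}^2dt\ll K^{11/6+\e}$. Therefore
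\begin{equation}\label{cont}
\int_\R\abs{\beta(t)}(1+\abs t)^{-3/2}\,dt<\infty .
\end{equation}
The pole of $\zeta(1+2it)$ shows that $\beta(t)\ll\abs t$ near $t=0$.

For $s=\sigma+i\tau$ with $\sigma\in\{-1/4,2\}$, and for real $t$, Stirling's formula gives
\begin{equation}\label{stirling}
G(s,t)\ll
\begin{cases}
(1+\abs\tau)^{-\sigma}\big(1+\big|\abs\tau-\abs t\big|\big)^{\sigma-1}e^{-\max(0,\abs t-\abs\tau)}&\text{in (a)},\\[2pt]
(1+\abs\tau)^{-1/2}e^{-|\abs\tau-\abs t|}&\text{in (b)}.
\end{cases}
\end{equation}
For $t\ne0$, the only poles of $G(s,t)/s$ in $\Re s\ge-1/4$ are simple poles at $s=1/2\pm it$. There is no pole at $s=0$, because of the factor $1/\G(s)$. We have
\begin{align*}
r(t)&:=\res_{s=1/2+it}\frac{G(s,t)}s\\
&\phantom{:}=\sqrt\pi\,(4\pi h)^{-it}\,W(t)N(\tfrac12+it)\frac{\G(2it)}{\G(3/2+it)}
\ll\frac1{\abs t(1+\abs t)^{1/2}} .
\end{align*}
The coefficients in Theorem \ref{ap} are $b(0)=0$ and
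\begin{equation}\label{bt}
b(t)=r(t)\sum_{t_j=\abs t}\beta_j\qquad(t\neq0).
\end{equation}

We next derive an explicit formula. In case (a) it is a variant of Jutila's formula \cite{Ju}; see also \cite[Section 2]{NPR}. The error term given there is at least $X^{1/2+\e}$, which is too large for our purpose. Fix a smooth function $\phi\ge0$ supported in $[-1,1]$ with integral $1$, and put $\Phi(s)=\int\phi(v)e^{sv}dv$. Then $\Phi(0)=1$, and $\Phi$ decays rapidly in vertical strips.

\begin{prop}\label{explicit}
Let $T=e^{0.57S}$. As $S\to\infty$ we have, uniformly for $S\le u\le1.1S$,
\[
R(u)=\sum_\pm\sum_j\beta_j\,r(\pm t_j)\,\Phi\Big(\frac{1/2\pm it_j}T\Big)e^{\pm it_ju}+o(1).
\]
\end{prop}

\begin{proof}
Let $X=e^u$. By \eqref{AB} and Mellin inversion,
\begin{align*}
A(X)+O\big((1+X/T)X^\e\big)&=\int\phi(v)B(Xe^{v/T})\,dv\\
&=\frac1{2\pi i}\int_{(2)}D(s)\Phi(s/T)X^s\frac{ds}s .
\end{align*}
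We insert \eqref{expansion}. By \eqref{disc}, \eqref{cont} and \eqref{stirling} we may integrate term by term. In each term we move the line to $\Re s=-1/4$.

Separating the ranges $\abs\tau<\abs t/2$ and $\abs\tau\ge\abs t/2$ in \eqref{stirling}, we find
\[
\int_{(-1/4)}\abs{G(s,t)\Phi(s/T)}\frac{\abs{ds}}{\abs s}\ll(1+\abs t)^{-3/4}(1+\abs t/T)^{-3}.
\]
By \eqref{disc} and \eqref{cont}, the new integrals contribute $O(X^{-1/4}T^{5/4})$ in total. After division by $\sqrt X$ the errors so far are
\[
\ll X^{-1/2+\e}+X^{1/2+\e}T^{-1}+X^{-3/4}T^{5/4}\ll e^{-S/100}.
\]

The residues from the discrete spectrum give the stated sum. Those from the continuous spectrum give
\[
\frac1{4\pi}\int_\R\big(\beta(t)+\beta(-t)\big)r(t)\,\Phi\Big(\frac{1/2+it}T\Big)e^{itu}\,dt .
\]
The function $(\beta(t)+\beta(-t))r(t)$ is integrable, by \eqref{cont} and the bound for $\beta$ near $0$. By dominated convergence we may replace $\Phi$ by $1$ at the cost of $o(1)$. The integral then tends to zero by the Riemann--Lebesgue lemma.
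\end{proof}

\subsection{Mean square approximation}

We use Gallagher's lemma \cite[Lemma 1]{Ga} in the following form. If $\sum\abs{z_j}<\infty$ and $J$ is an interval of length at most $H$, then
\begin{equation}\label{gallagher}
\int_J\Big|\sum_jz_je^{\pm it_ju}\Big|^2du\ll H\sum_{m\in\Z}\Big(\sum_{m\le Ht_j<m+1}\abs{z_j}\Big)^2 .
\end{equation}

Fix a large $K$, and let $S\to\infty$ in Proposition \ref{explicit}. The terms with $t_j\le K$ sum to $R_K(u)+o(1)$. The terms with $t_j>T^2$ contribute $O(T^{-2})$, by \eqref{disc} and the decay of $\Phi$. To the remaining terms we apply \eqref{gallagher} with $H=S$.

We cover $(K,T^2]$ by the partitions $\mathcal I_{K'}$ with $K'=2^nK\le T^2$. Their members have length $\asymp1/\log K'\gg1/S$. So an interval of length $1/S$ meets only $O(1)$ of them. Since $r(\pm t_j)\ll t_j^{-3/2}$, Proposition \ref{key} gives
\[
\frac1S\int_S^{1.1S}\abs{R(u)-R_K(u)}^2du
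\ll\sum_{n\ge0}\frac1{\log(2^nK)\,(\log\log(2^nK))^2}+o(1).
\]
The series is $O(1/\log\log K)$. Adding these estimates over the intervals $[1.1^{-m}S,1.1^{1-m}S]$ proves the inequality in Theorem \ref{ap}.

It follows that $b(t)$ is the mean value of $R(u)e^{-itu}$. As $R$ is real, so is $R_K$. By the Kronecker--Weyl theorem $R_K$ has a limiting distribution $\mu_K$, with mean zero and variance $\sum_{\abs t\le K}\abs{b(t)}^2$.

Let $\mu^S$ be the distribution of $R(u)$ for $u$ uniform in $[0,S]$, and let $W_2$ be the quadratic Wasserstein distance. The inequality just proved gives
\[
\limsup_{S\to\infty}W_2(\mu^S,\mu_K)\ll(\log\log K)^{-1/2}.
\]
The metric $W_2$ is complete, and convergence in it means convergence of the integrals of all continuous functions of at most quadratic growth \cite[Theorems 6.9 and 6.18]{Vi}. Hence $\mu^S$ converges to a measure $\mu$, which is also the limit of the $\mu_K$. This proves Theorems \ref{main} and \ref{ap}, except for the positivity of $\sigma_A$.

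\begin{rem}
We may also apply \eqref{gallagher} with $H=1$. A unit interval meets $O(\log K)$ members of $\mathcal I_K$, so we obtain
\[
\frac1X\int_X^{2X}A(x)^2\,dx\ll\frac{X\log X}{(\log\log X)^2}.
\]
\end{rem}

\subsection{Positivity of the variance}

Suppose that $\sigma_A=0$. Since $r(t)\ne0$, we then have $\sum_{t_j=t}\beta_j=0$ for every $t$. So the sum over $j$ in \eqref{expansion} vanishes.

In case (b), \eqref{contb} and \eqref{stirling} now give $D(2+i\tau)\ll\abs\tau^{-1/12+\e}$ as $\abs\tau\to\infty$. This is impossible, because the mean value of $D(2+i\tau)$ is $\alpha(1)\ne0$.

In case (a) we take the $h$th Fourier coefficient in the spectral expansion of $y^k\abs f^2$. The cusp forms drop out, and we are left with
\begin{equation}\label{laplace}
y^{k-1/2}\sum_n\alpha(n)n^{k-1}e^{-2\pi(2n-h)y}=\frac1{4\pi}\int_\R W(t)\beta(t)K_{it}(2\pi hy)\,dt .
\end{equation}
From $K_{it}(a)=\int_0^\infty e^{-a\cosh v}\cos(tv)\,dv$ we get
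\begin{gather*}
K_{it}(a)=\frac{a^{k+1/2}}{\G(k+1/2)}\int_1^\infty e^{-ax}J(x,t)\,dx,\\
J(\cosh\varrho,t)=\int_0^\varrho(\cosh\varrho-\cosh v)^{k-1/2}\cos(tv)\,dv .
\end{gather*}
Substitute $v=\varrho\theta$. Then $J$ becomes $\varrho^{2k}$ times the Fourier transform, at $\varrho t$, of $(1-\theta^2)^{k-1/2}$ times a smooth function on $[-1,1]$. The first $k+2$ derivatives of that function are $O(e^{C\varrho})$ for some $C=C(k)$. Hence
\[
J(x,t)\ll\varrho^{2k}e^{C\varrho}(1+\varrho\abs t)^{-k-1/2}\ll x^{C+1}(1+\abs t)^{-k-1/2}.
\]
By \eqref{cont}, the integral $\int W(t)\beta(t)J(x,t)\,dt$ is therefore a continuous function of $x$, of polynomial growth. By \eqref{laplace}, a constant multiple of it has the same Laplace transform as the step function $\sum_{2n-h\le hx}\alpha(n)n^{k-1}$. So this step function has no jumps. That is, $\lambda_f(n)\lambda_f(n+h)=0$ for all $n$.

To rule this out we use Serre's theorem \cite{Ser}, which implies that the sum of $1/p$ over the primes with $\lambda_f(p)=0$ converges. Let $z>h$ be large. Choose an arithmetic progression, with modulus composed of primes $p\le z$, on which the following hold:
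\begin{itemize}
\item no odd prime $p\le z$ divides $n(n+h)$;
\item if $h$ is even, then $n$ is odd;
\item if $h$ is odd, then $2^a\,\|\,n$, where $a\in\{1,2\}$ and $\lambda_f(2^a)\ne0$.
\end{itemize}
If $\lambda_f(n)\lambda_f(n+h)=0$ for such an $n$, then some prime $p>z$ divides $n(n+h)$, and either $\lambda_f(p)=0$ or $p^2\mid n(n+h)$. These $n$ have upper density
\[
\ll\frac1z+\sum_{p>z,\ \lambda_f(p)=0}\frac1p
\]
in the progression. This is less than $1$ for large $z$, a contradiction.

\section{The spectral coefficients in short intervals}\label{hecke}

It remains to prove Proposition \ref{key}. We write
\[
\abs{\beta_j}=\tilde a_j\abs{\lambda_j(h)}\,\tilde c_j,\qquad
\tilde a_j=\abs{a_j(1)}e^{-\pi t_j/2},\qquad
\tilde c_j=\frac{\abs{c_j}e^{\pi t_j/2}}{W(t_j)}.
\]
We study the Hecke eigenvalues first under the weights $\tilde a_j^2$ and then under the weights $\tilde c_j^2$.

\subsection{Fourier coefficients}

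\begin{lem}\label{window}
Let $K$ be large and $K\le\tau\le2K$. For any complex numbers $x_m$,
\[
\sum_{\abs{t_j-\tau}\le1/\log K}\tilde a_j^2\,\Big|\sum_{m\le K^{1/5}}x_m\lambda_j(m)\Big|^2\ll\frac K{\log K}\sum_m\abs{x_m}^2 .
\]
\end{lem}

\begin{proof}
Kuznetsov's formula \cite[Theorem 2.2]{Mo} states that
\begin{multline*}
\sum_j\frac{a_j(m)\overline{a_j(n)}}{\cosh\pi t_j}g(t_j)+\frac1{4\pi}\int_\R\frac{a(t,m)\overline{a(t,n)}}{\cosh\pi t}g(t)\,dt\\
=\frac{\delta_{m,n}}{\pi^2}\int_\R t\tanh(\pi t)g(t)\,dt+\sum_{c\ge1}\frac{S(m,n;c)}c\,g^+\Big(\frac{4\pi\sqrt{mn}}c\Big),
\end{multline*}
where
\[
g^+(x)=\frac{2i}\pi\int_\R\frac{J_{2it}(x)}{\cosh\pi t}\,t\,g(t)\,dt .
\]
It holds if $g$ is even, and is holomorphic and $O((1+\abs t)^{-2-\e})$ in $\abs{\Im t}\le1/2+\e$. We take
\[
g(t)=\sum_\pm\eta\big(\tfrac12(t\pm\tau)\log K\big),\qquad\eta(y)=\Big(\frac{\sin(y/4)}{y/4}\Big)^4 .
\]
Then $g\ge0$ on $\R$, and $g(t)\gg1$ for $\abs{t-\tau}\le1/\log K$. Multiply the formula by $x_m\overline{x_n}$ and sum over $m$ and $n$. All the spectral terms are non-negative. The diagonal term is $O(K(\log K)^{-1}\sum\abs{x_m}^2)$.

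In $g^+$ we move the line to $\Im t=-3/8$. Poisson's integral gives $J_{2it}(x)\ll x^{3/4}/\abs{\G(2it+1/2)}$ on this line. Also $\eta(y)\ll e^{\abs{\Im y}}(1+\abs y)^{-4}$. Hence
\[
g^+(x)\ll x^{3/4}K^{1/4+3/16}.
\]
By Weil's bound, the sum over $c$ is $\ll(m,n)^{1/2}(mn)^{3/8}K^{7/16}\ll K^{1/4+7/16}$. Since $(\sum\abs{x_m})^2\le K^{1/5}\sum\abs{x_m}^2$, the Kloosterman terms contribute $O(K^{9/10}\sum\abs{x_m}^2)$.
\end{proof}

\subsection{Periods}

Let $Y_\ell=\G_0(\ell)\backslash\mathrm{PSL}_2(\R)$, with its invariant probability measure, and let $Y=Y_1$. Let $\pi_j\subset L^2(Y)$ be the irreducible subspace generated by $g\mapsto u_j(gi)$. We write $\Psi_j$ for the projection of a vector $\Psi\in L^2(Y)$ to $\pi_j$.

Put $\delta_\ell=\operatorname{diag}(\ell^{1/2},\ell^{-1/2})$. Let $\T_\ell\Psi(g)$ be the average of $\Psi(\delta g)$ over the cosets $\delta\in\G\backslash\G\delta_\ell\G$. There are $\deg\ell=\ell\prod_{p\mid\ell}(1+1/p)$ of these cosets. The operators $\T_\ell$ are commuting self-adjoint contractions. They satisfy $\T_\ell\T_m=\T_{\ell m}$ for $(\ell,m)=1$, and
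\begin{equation}\label{tree}
\T_p\T_{p^a}=\frac p{p+1}\T_{p^{a+1}}+\frac1{p+1}\T_{p^{a-1}}\qquad(a\ge1).
\end{equation}
The operator $\T_p$ acts on $\pi_j$ by the scalar $w_p\lambda_j(p)$, where $w_p=\sqrt p/(p+1)$.

Let $Q=h$ in case (a) and $Q=2dh$ in case (b). From now on all primes $p$ and all integers $\ell$ are coprime to $Q$.

\begin{lem}\label{vector}
There is a multiplicative function $\kappa$, with values in $[0,1]$, such that
\[
\kappa(p^a)\ll\frac1p\quad(1\le a\le4),\qquad\sum_{p\le P}\kappa(p)=\log\log P+O(1),
\]
and with the following property. For every large $K$ there is a vector $\Psi\in L^2(Y)$ with
\begin{align}
\tilde c_j^2&\ll K^2\norm{\Psi_j}^2&&\text{for }K<t_j\le2K,\label{dominate}\\
\ip{\T_\ell\Psi}\Psi&=\kappa(\ell)+O(K^{-1/2})&&\text{for }\ell\le K.\label{coefficient}
\end{align}
\end{lem}

\begin{proof}[Proof in case \textup{(a)}]
Let $F(g)$ be the multiple of $j(g,i)^{-k}f(gi)$ that has norm $1$ in $L^2(Y)$, where $j$ is the usual automorphy factor. It is a bounded function. We have $\T_\ell F=\omega(\ell)F$, with $\omega$ real and multiplicative and $\omega(p)=w_p\lambda_f(p)$.

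We take $\kappa=\omega^2$. Deligne's bound and \eqref{tree} give $\omega(p^a)\ll p^{-1/2}$ for $1\le a\le4$. Rankin--Selberg theory gives $\sum_{p\le P}\lambda_f(p)^2/p=\log\log P+O(1)$. So $\kappa$ satisfies the stated estimates. We define
\[
\Psi(g)=F(gn_K)\overline{F(gn_{-K})},\qquad n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix}.
\]

To prove \eqref{coefficient}, put $\Xi(g)=F(\delta_\ell g)\overline{F(g)}$. Regrouping the four factors gives
\[
\ip{\T_\ell\Psi}\Psi=\int_{Y_\ell}\Psi(\delta_\ell g)\overline{\Psi(g)}\,dg=\int_{Y_\ell}\Xi(gn_{2K})\overline{\Xi(g)}\,dg .
\]
The function $\Xi$ is right invariant under $\mathrm{SO}(2)$. It is bounded independently of $\ell$, and its mean is $\ip{\T_\ell F}F=\omega(\ell)$. Expand it spectrally on $\G_0(\ell)\backslash\HH$. In the last integral, each spectral component is multiplied by its spherical function at the distance $\varrho=\dist(i,2K+i)=2\log K+O(1)$.

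The constant component gives $\omega(\ell)^2$. By Selberg's theorem \cite{Se} all other components have eigenvalue at least $3/16$. Their spherical functions are therefore $O(e^{-\varrho/4})=O(K^{-1/2})$. This proves \eqref{coefficient}.

To prove \eqref{dominate}, we consider for $z,w\in\HH$ the function on $Y$
\[
\Omega_{z,w}(g)=\Big(\frac{gz-\overline{gw}}{2i}\Big)^kf(gz)\overline{f(gw)} .
\]
It is bounded, locally uniformly in $(z,w)$. As an element of $L^2(Y)$ it depends holomorphically on $(z,\bar w)$. For $w=z$ its projection to $\pi_j$ is $g\mapsto c_ju_j(gz)$.

We realize $\pi_j$ on $L^2(\R)$, in the line model of the principal series. The identification is unitary up to an absolute constant. It takes $g\mapsto u_j(gz)$ to $p_{z,z}$, where
\[
p_{z,w}(x)=\left(\frac{(z-\bar w)/2i}{(z-x)(\bar w-x)}\right)^{1/2+it_j}.
\]
The power is defined by the principal logarithms of the three factors. The vector $p_{z,w}\in L^2(\R)$ is also holomorphic in $(z,\bar w)$. Two such functions that agree for $w=z$ agree everywhere. So the projection of $\Omega_{z,w}$ to $\pi_j$ corresponds to $c_jp_{z,w}$ for all $z$ and $w$.

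Now let $z=K+i$ and $w=-K+i$. Then $(z-\bar w)/2i=1-iK$, and $\Omega_{z,w}$ is a fixed multiple of $(1-iK)^k\Psi$. For $\abs x\ge2K$ we have
\[
\arg(1-iK)\le-\frac\pi2+\frac1K,\qquad\arg(z-x)+\arg(\bar w-x)\ge-\frac1K .
\]
Hence $\abs{p_{z,w}(x)}^2\gg Kx^{-2}e^{\pi t_j-4t_j/K}$ for these $x$. For $t_j\le2K$ we conclude that
\[
K^{2k}\norm{\Psi_j}^2\gg c_j^2\int_\R\abs{p_{z,w}(x)}^2dx\gg c_j^2e^{\pi t_j}.
\]
This gives \eqref{dominate}.
\end{proof}

\begin{proof}[Proof in case \textup{(b)}]
We take $\kappa(\ell)=\rho_0(\ell)/\deg\ell$, where
\[
\rho_0(\ell)=\prod_{p\mid\ell}(1+\chi_{-4d}(p))
\]
is the number of roots of $\nu^2+d$ modulo $\ell$. The estimates for $\kappa$ follow from Mertens' theorem in progressions.

Let $\psi(z,w)$ be the point-pair invariant of total mass $1$ that is constant for $\dist(z,w)\le c/K$ and zero otherwise. Its Selberg transform is $\int\psi(z,i)y^{1/2+it}\,dx\,dy/y^2$. If $c$ is a small absolute constant, this differs from $1$ by at most $1/2$ for $\abs t\le2K$. Put
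\[
\Psi^0(z)=\sum_{w\in\Lambda}\psi(z,w),\qquad\Psi=\Psi^0/\norm{\Psi^0}.
\]
Then $\norm{\Psi^0}\asymp K$ and $\abs{\ip{\Psi^0}{u_j}}\gg\abs{c_j}=\tilde c_j$ for $t_j\le2K$. This gives \eqref{dominate}.

By unfolding, $\ip{\T_\ell\Psi^0}{\Psi^0}$ is a fixed multiple of
\begin{equation}\label{pairs}
\sum_{w\in\G\backslash\Lambda}\frac1{\abs{\G_w}\deg\ell}\sum_{\delta\in\G\backslash\G\delta_\ell\G}\ \sum_{w'\in\Lambda}(\psi*\psi)(\delta w,w').
\end{equation}
Let $q$ be the form of discriminant $-4d$ with root $w$. Modulo $\G$, the points $\delta w$ are the roots of the restrictions of $q$ to the lattices $\Z v+\ell\Z^2$, for $v\in\mathbb P^1(\Z/\ell\Z)$. These restrictions have discriminant $-4d\ell^2$.

For the roots of two positive definite forms $[a_1,b_1,c_1]$ and $[a_2,b_2,c_2]$, with discriminants $D_1$ and $D_2$, the hyperbolic cosine of the distance is
\[
\frac{2a_1c_2+2a_2c_1-b_1b_2}{\sqrt{D_1D_2}}.
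\]
Hence $4d\ell\cosh\dist(\delta w,w')$ is an integer. So either $\delta w=w'$ or $\dist(\delta w,w')\gg\ell^{-1/2}$. For $\ell\le K$ and $K$ large, only the terms with $\delta w=w'$ contribute to \eqref{pairs}.

Finally, $\delta w\in\Lambda$ if and only if the restricted form is divisible by $\ell$. This means that $q(v)\equiv0\pmod\ell$, which holds for exactly $\rho_0(\ell)$ points $v$. Thus \eqref{pairs} equals $\kappa(\ell)$ times its value at $\ell=1$, and \eqref{coefficient} holds with no error term.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $P=K^{1/20}$, and put
\[
L_j=\sum_{p\le P}w_p\lambda_j(p),\qquad V=\sum_{p\le P}\kappa(p)=\log\log K+O(1).
\]
We show that $L_j$ is typically near $0$ for the weights $\tilde a_j^2$, and near $V$ for the weights $\tilde c_j^2$.

As $p\nmid h$, the Hecke relations give
\[
\lambda_j(h)L_j^2=2\sum_{p<p'\le P}w_pw_{p'}\lambda_j(hpp')+\sum_{p\le P}w_p^2\big(\lambda_j(hp^2)+\lambda_j(h)\big).
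\]
The indices are at most $hP^2\le K^{1/5}$. After collecting equal indices, the squares of the coefficients have sum $O(V^2)$. So Lemma \ref{window} gives, for every $I\in\mathcal I_K$,
\begin{equation}\label{first}
\sum_{t_j\in I}\tilde a_j^2\lambda_j(h)^2\ll\frac K{\log K},\qquad
\sum_{t_j\in I}\tilde a_j^2\lambda_j(h)^2L_j^4\ll\frac{KV^2}{\log K}.
\end{equation}

Next let $\Psi$ be as in Lemma \ref{vector}, and put $\mathcal L=\sum_{p\le P}(\T_p-\kappa(p))$. This operator acts on $\pi_j$ by $L_j-V$. By \eqref{dominate} and Bessel's inequality,
\[
\sum_{K<t_j\le2K}\tilde c_j^2(L_j-V)^4\ll K^2\norm{\mathcal L^2\Psi}^2=K^2\ip{\mathcal L^4\Psi}\Psi .
\]
By \eqref{tree}, a product of operators $\T_p$ is a convex combination of operators $\T_\ell$. Thus $\mathcal L^4$ is a combination of the $\T_\ell$ with $\ell\le P^4$, and its coefficients have absolute sum $O(P^4)$. Let $\mathbb E$ be the linear functional on the Hecke algebra with $\mathbb E\T_\ell=\kappa(\ell)$. By \eqref{coefficient},
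\[
\ip{\mathcal L^4\Psi}\Psi=\mathbb E\mathcal L^4+O(P^4K^{-1/2})=\mathbb E\mathcal L^4+O(1).
\]

Since $\kappa$ is multiplicative, $\mathbb E$ factors over distinct primes. Also $\mathbb E(\T_p-\kappa(p))=0$. For $1\le m\le4$, the coefficient of $\T_1$ in $\T_p^m$ is at most $1/(p+1)$, so $\mathbb E\T_p^m\ll1/p$. It follows that $\mathbb E(\T_p-\kappa(p))^m\ll1/p$ for $m=2$ and $m=4$.

When we expand $\mathbb E\mathcal L^4$, every term in which some prime occurs exactly once vanishes. The other terms contribute $O(V^2)$. Together with $\norm\Psi\ll1$, this gives
\begin{equation}\label{second}
\sum_{K<t_j\le2K}\tilde c_j^2\ll K^2,\qquad
\sum_{K<t_j\le2K}\tilde c_j^2(L_j-V)^4\ll K^2V^2 .
\end{equation}

To finish, we multiply $\abs{\beta_j}$ by $2V^{-2}\big(L_j^2+(L_j-V)^2\big)$, which is at least $1$. By Cauchy--Schwarz and \eqref{first},
\[
\Big(\sum_{t_j\in I}\abs{\beta_j}\Big)^2\ll\frac K{V^4\log K}\sum_{t_j\in I}\tilde c_j^2\big(V^2+(L_j-V)^4\big).
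\]
Summing over $I\in\mathcal I_K$ and using \eqref{second}, we obtain the bound $K^3/(V^2\log K)$. This proves the proposition. \qed

\begin{rem}
The first estimate in \eqref{second} is Good's bound \cite{Go} in case (a), and a consequence of the local Weyl law in case (b). Used alone, it gives Proposition \ref{key} without the factor $(\log\log K)^2$. The series in the proof of Theorem \ref{ap} would then diverge.
\end{rem}

\end{document}
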